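\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,fullpage,hyperref}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fs}{\mathfrak s}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\CH}{\mathcal H}
\newcommand{\CT}{\mathcal T}
\newcommand{\CY}{\mathcal Y}
\newcommand{\e}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\bx}{\boxtimes}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\mon}{mon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
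\title{A Verlinde formula for all automorphisms of the block algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the trace on conformal blocks of every automorphism of the block algebra that is linear over the functions on the curve. The simple Lie algebra, the level, the genus and the number of marked points are arbitrary. For constant automorphisms we recover Hong's formula, with a sign correction in type $A_{2m}$. For automorphisms with values in the adjoint group we obtain the trace formula conjectured by Fuchs and Schweigert. We also prove a twining formula between conformal blocks for $sl_{mN}$ on a curve and for $sl_m$ on a cyclic cover.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The dimensions of spaces of conformal blocks are given by the Verlinde formula \cite{TUY,Fa,Te,Be1}. These spaces have many symmetries, and one would like formulas of the same kind for their traces.

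Let $\fg$ be a complex simple Lie algebra, $G$ its simply connected group and $Z$ the center of $G$. Let $P_\ell$ be the set of highest weights of the irreducible integrable $\hat\fg$-modules $\CH_\lambda$ of level $\ell$. Let $C$ be a smooth connected projective curve of genus $g$ with marked points $\vec p=(p_1,\dots,p_n)$, and put $U=C\setminus\vec p$. The \emph{block algebra} $\fg(U)$ acts on $\CH_{\lambda_1}\otimes\dots\otimes\CH_{\lambda_n}$. Its coinvariants form the space of conformal blocks $V_{\fg,\ell,\vec\lambda}(C,\vec p)$.

A diagram automorphism $\sigma$ of $\fg$ acts on this space when it fixes the $\lambda_i$. Up to a sign discussed in Example \ref{sign}, Hong's theorem \cite[Theorem 1.2]{Ho} can be written as
\begin{equation}\label{hong}
\tr\big(\sigma\,|\,V_{\fg,\ell,\vec\lambda}(C,\vec p)\big)=\sum_{c\in\CT^\sigma_\ell}(S^\sigma_{0c})^{2-2g-n}\prod_{i=1}^nS^\sigma_{\lambda_ic}.
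\end{equation}
Here $\CT^\sigma_\ell$ is a finite set of conjugacy classes in $G\sigma$, and $S^\sigma$ is a unitary matrix. For $\sigma=1$ we have $\CT^1_\ell\simeq P_\ell$, and \eqref{hong} is the Verlinde formula.

A general $\mathcal O(U)$-linear automorphism of $\fg(U)$ is a regular map $\gamma:U\to\Aut(\fg)$. It takes values in one component $\Ad(G)\sigma$. A multivalued lift of $\gamma$ to $G\sigma$ has a monodromy $\mon_\gamma:H_1(U,\bbZ)\to Z$. Let $Z_\gamma$ be its image and $J_i$ its value on a small positive loop around $p_i$. At $p_i$ the map $\gamma$ induces an automorphism of $\hat\fg$. Its class is the element $\omega_i=J_i\sigma$ of the automorphism group $Z\rtimes\mathrm{Out}(\fg)$ of the \emph{affine} Dynkin diagram.

If $\lambda_i$ lies in the fixed set $P_\ell^{\omega_i}$, this automorphism lifts to $\CH_{\lambda_i}$. The lifts induce an operator $\Theta_\gamma$ on conformal blocks. Each lift is unique up to a scalar, so a normalization is needed. We require the lifts to be \emph{coherent}, that is, compatible with the embeddings $\CH_{\lambda+\lambda'}\subset\CH_\lambda\otimes\CH_{\lambda'}$ for all levels at once. This determines the whole family of operators $\Theta_\gamma$ up to one character of the lattice of tuples $(\ell,\vec\lambda)$.

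If $\sigma\ne1$, the group $Z/(1-\sigma)Z$ has order at most $2$. In Section \ref{smat} we fix an element $J\in Z$ that generates it, with $J=1$ if it is trivial. Call $\gamma$ \emph{reduced} if either $\sigma=1$, or $\mon_\gamma=J^d$ for a class $d\in H^1(U,\bbZ)$ whose values on the small loops are $0$ or $\pm1$. Every $\gamma$ is conjugate to a reduced one (Lemma \ref{inner}), so no generality is lost by this condition.

Section \ref{smat} defines explicit unitary matrices $S^{\omega}$ for the classes $\omega$ that occur. Their rows are indexed by $P_\ell^\omega$ and their columns by a subset of $\CT_\ell^\sigma$. For $\omega\in Z$, the matrix $S^\omega$ is the Kac--Peterson matrix of the orbit Lie algebra of $(\hat\fg,\omega)$. Our main result is the following.

\begin{theorem}\label{main}
Let $\gamma$ be reduced. There are coherent lifts such that, for every level $\ell$ and all $\lambda_i\in P_\ell^{\omega_i}$, the operator $\Theta_\gamma$ has finite order and
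\begin{equation}\label{formula}
\tr\big(\Theta_\gamma\,|\,V_{\fg,\ell,\vec\lambda}(C,\vec p)\big)=\sum_{c\in(\CT^\sigma_\ell)^{Z_\gamma}}(S^\sigma_{0c})^{2-2g-n}\prod_{i=1}^nS^{\omega_i}_{\lambda_ic}.
\end{equation}
The sum is over the classes fixed under multiplication by $Z_\gamma$. If $\gamma=\sigma$ is constant, one may take the lifts that fix the highest weight vectors.
\end{theorem}

The formula also holds on nodal curves when $\gamma$ is regular at the nodes (Remark \ref{nodal}).

The case $\sigma=1$ was conjectured by Fuchs and Schweigert \cite{FS1}, in genus zero and in higher genus. They constructed the operators in genus zero and showed that they have finite order. Their survey \cite{FS2} lists two trace conjectures: formula (9) there is this one, and formula (10) corresponds to \eqref{hong}. To our knowledge, the first was known only in special cases.
\begin{itemize}
\item Beauville \cite{Be2}, Andersen--Masbaum \cite{AM} and Oprea \cite{Op} computed traces of torsion line bundles in type $A$, for classes coming from the closed curve.
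\item The related symplectic Verlinde formula for non-simply connected groups was proved by Meinrenken \cite{Me} for at most one boundary component, and by Krepski--Meinrenken \cite{KM} for $SO(3)$.
\end{itemize}
In another direction, Hong--Kumar \cite{HK} developed twisted conformal blocks, and Deshpande--Mukhopadhyay \cite{DM} computed their dimensions using crossed modular categories. We know of no earlier formula in the mixed case, where both $\sigma$ and the monodromy are nontrivial.

\begin{remark}
For $\sigma=1$ in genus zero we prove more. The lifts and all phases are explicit (Theorem \ref{genus0}), and so is the form of the group law (Lemma \ref{law}). Thus the character of the whole group of symmetries is determined there. In positive genus we do not compare the normalizations for different $\gamma$. Such a comparison would be needed to deduce the Verlinde formula for non-simply connected groups with several marked points. We also do not treat twisted conformal blocks.
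\end{remark}

The proof is completed in Section \ref{proof}. Its first two steps follow the plan of \cite{Ho}: we degenerate the curve, and we prove a Kac--Walton formula using Teleman's vanishing theorem. This handles a sphere with at most two nontrivial $J_i$, which is enough when $\sigma\neq1$.

For $\sigma=1$ these steps leave an unknown phase in each term of \eqref{formula}. To find the phases, we use Li's $\Delta$-operators \cite{Li} to move $\Theta_\gamma$ into the modular tensor category of $\hat\fg$. There we apply the standard Hopf link proof of the Verlinde formula (see \cite[\S3.1]{BK}) and evaluate the resulting matrix by a Gauss sum. The use of orbit Lie algebras for these matrices was proposed in \cite{FSS2}. Their interpretation in terms of one-point blocks on a torus is due to Bantay \cite{Ba}.

\begin{example}\label{sign}
In type $A_{2m}$ at even level, our set $\CT^\sigma_\ell$ is the set used in \cite{Ho} translated by the central element $-1$ of $Sp_{2m}$. This can change the sign of \eqref{hong}, and the change is necessary.

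Take $sl_3$ at level $2$, with three copies of the adjoint representation on $\bbP^1$. The dual of the space of conformal blocks is spanned by $\tr(XYZ+YXZ)$. Indeed, up to a scalar this is the only invariant trilinear form that vanishes on the $sl_2$ of the highest root. The lift of $\sigma$ fixing the highest weight vector has the form $X\mapsto BX^TB^{-1}$, so its trace is $+1$. The formula stated in \cite[Theorem 1.2]{Ho} gives
\[
\frac1{10}\sum_{t^5=1}(t+t^{-1})^3(2-t^2-t^{-2})=-1 .
\]
Our formula sums over $t^5=-1$ and gives $+1$. The discrepancy arises because, in this type, $\sigma$ acts by $-1$ on the root vectors of the affine node.
\end{example}

In type $A$ the trace is again a multiple of a Verlinde number. Let $\fg=sl_{mN}$ and $\sigma=1$, and let $Z_\gamma$ have order $N$. The monodromy defines a connected cyclic cover $\tilde C\to C$ of degree $N$, of genus $\tilde g$. A weight of level $kN$ fixed by $Z_\gamma$ has $m$-periodic affine Dynkin labels, so it defines a weight $\check\lambda$ of level $k$ for $sl_m$.

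\begin{theorem}\label{twining}
Suppose that for each $i$, either $J_i$ generates $Z_\gamma$, or $J_i=1$ and $\lambda_i=0$. Let $\vec q$ be the ramification points in $\tilde C$, carrying the weights $\check\lambda_i$. With the lifts of Theorem \ref{main},
\[
\tr\big(\Theta_\gamma\,|\,V_{sl_{mN},kN,\vec\lambda}(C,\vec p)\big)=\Big(\frac{k+m}{m}\Big)^{\tilde g-g}\dim V_{sl_m,k,(\check\lambda_i)}(\tilde C,\vec q).
\]
For $m=1$ the dimension on the right is understood to be $1$.
\end{theorem}

For unramified covers of odd degree this is the trace formula of Oprea \cite{Op}.

\section{Affine diagram automorphisms and their $S$-matrices}

\subsection{Pinned loops}
Fix a maximal torus $T$ with Lie algebra $\fh$. Identify $\fh$ with $\fh^*$ so that long roots have square length $2$. Then the coroot, coweight and weight lattices satisfy $\check Q\subset\check P\subset P$. Write $\e(x)=\exp(2\pi ix)$, both for numbers and for elements of $\fh$. The group $\hat W=W\ltimes\check Q$ has fundamental alcove $\mathcal A$. At level $k$ it acts with its translations multiplied by $k$. Put $\kappa=\ell+\check h$ and $y_\lambda=\lambda+\rho$.

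For a $\sigma$-invariant dominant weight $\nu$, let $\sigma$ act on $V_\nu$ fixing the highest weight vector. Let $\chi_\nu$ be the resulting character of $G\rtimes\langle\sigma\rangle$. We have $V_\nu^*\simeq V_{\nu^*}$ as modules over this group \cite[proof of Lemma 5.5]{Ho}.

For $a\in\check P$ and $s\in N(T)\sigma$, the loop $u(t)=t^as$ acts on $\hat\fg$. Here $t^a$ sends $x_\alpha(k)$ to $x_\alpha(k+(\alpha,a))$, and $h(k)$ to $h(k)+\delta_{k0}(a,h)\mathsf c$, where $\mathsf c$ is the central element. The induced action on weights of level $k$ is $y\mapsto sy-ka$.

Call $u$ \emph{pinned} if $\Ad u$ permutes the Chevalley generators $e_i$ of $\hat\fg$. Its class is then $\omega=\e(a)\sigma$. A nontrivial $\sigma$ fixes $e_0$, except in type $A_{2m}$, where $\sigma(e_0)=-e_0$. In that type we still call $u=\sigma$ pinned, and we use no other loop with $\sigma\ne1$.

\begin{lemma}
Every element of $Z$ is the class of a pinned loop, unique up to $Z$. These loops form a finite abelian group $\tilde Z$.
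\end{lemma}
\begin{proof}
For $\omega\in Z$, the extended affine Weyl group gives a loop $u$ permuting the lines $\bbC e_i$ according to $\omega$. After multiplying by an element of $T$, we have $\Ad u(e_i)=e_{\omega i}$ for $i\ne0$, and $\Ad u(e_0)=be_{\omega0}$. This determines $u$ up to $Z$. By \cite{Ko}, some invariant polynomial takes the value $t\prod b_i^{m_i}$ on $\sum b_ie_i$, where the $m_i$ are the marks. Since $m_{\omega0}=1$, we get $b=1$.

The homomorphism $u\mapsto s$ is injective on $\tilde Z$. Its image centralizes the regular semisimple element $\sum e_i|_{t=1}$, so it lies in a torus.
\end{proof}

\subsection{Plane waves}
Fix a pinned loop $u=t^as$ of class $\omega$. Let $\fa\subset\fh_{\mathbb R}$ be the fixed space of $y\mapsto sy-a$, and let $\fs=\fh_{\mathbb R}^s$ be its direction.

We use the following facts from \cite[\S3]{FRS}. The centralizer $\hat W^\omega$ acts faithfully on $\fa$ as an irreducible affine Weyl group with alcove $\fa\cap\mathcal A$. It is trivial if $\fa$ is a point. Let $M$ be its translation lattice and $W_\omega$ its linear part. Each element of $W_\omega$ has a representative in $N(T)$ commuting with $s$; it is obtained by evaluating an $\omega$-invariant Tits lift at $t=1$.

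Put $Y=P\cap\kappa\fa$. If nonempty, $Y$ is a torsor under $P^s=P\cap\fs$, and $\hat W^\omega$ acts on it at level $\kappa$. The points $y_\lambda$ with $\lambda\in P_\ell^\omega$ represent the free orbits. Every point outside these orbits is fixed by a reflection.

Let $\epsilon(w)$ be the determinant on $\fs$ of the linear part of $w\in\hat W^\omega$. For $u=\sigma\neq1$ in type $A_{2m}$ we multiply this by an additional sign,
\begin{equation}\label{extra}
(-1)^{\kappa|\beta|^2/2}=(-1)^{(|wy|^2-|y|^2)/2\kappa}\qquad(y\in Y),
\end{equation}
where $\beta$ is the translation part of $w$. The two sides agree because $(P^\sigma,\check Q^\sigma)\subset2\bbZ$ in this type. In all cases $\epsilon$ is a character, and it equals $-1$ on reflections that have a fixed point in $Y$. So functions on $P_\ell^\omega$ are the same as $\epsilon$-equivariant functions on $Y$.

For $\xi\in\fs$ such that $\e(\kappa(\beta,\xi))=\epsilon(\beta)$ for all $\beta\in M$, define
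\[
\psi_\xi(y)=\sum_{w\in\hat W^\omega/M}\epsilon(w)\,\e((wy,\xi)).
\]
Take $\xi$ modulo $(P^s)^*\rtimes W_\omega$, where $*$ denotes the dual lattice in $\fs$. By Fourier analysis on $Y/\kappa M$, the nonzero $\psi_\xi$ form an orthogonal basis of the functions on $P_\ell^\omega$.

\subsection{The matrices $S^\omega$}\label{smat}

\emph{The case $u=\sigma$.} Here $M=\check Q^\sigma$. Jantzen's formula \cite{Ja} gives $\psi_\xi(y_\lambda)=\psi_\xi(\rho)\chi_\lambda(\sigma\e(\xi))$. Let $\CT_\ell^\sigma$ be the set of classes $c$ of the elements $\sigma\e(\xi)$ with $\psi_\xi\neq0$, and put
\[
S^\sigma_{0c}=|\psi_\xi(\rho)|\,|P^\sigma/\kappa M|^{-1/2},\qquad S^\sigma_{\lambda c}=S^\sigma_{0c}\,\chi_\lambda(c).
\]
This matrix is unitary. In the notation of \cite{Ho}, $(S^\sigma_{0c})^2=\Delta_\sigma/|T_{\sigma,\ell}|$. For $\sigma=1$ the classes are $t_\mu=\e(y_\mu/\kappa)$ with $\mu\in P_\ell$, and we write $S_{\lambda\mu}$. Multiplication by $Z$ on these classes corresponds to the action of $Z$ on $P_\ell$, up to inversion in $Z$.

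\smallskip
\emph{The case $\omega\in Z$.} A point of $\fa$ is \emph{special} if its stabilizer maps onto $W_\omega$. Let $x_0$ be the point of $\fa$ nearest to the origin. It is the barycenter of the $\omega$-orbit of the vertex $0$ of $\mathcal A$. Put $x_\omega=x_0$, except when $\omega\ne1$ and $\fg$ has type $B_r$ or $C_{2r}$. In those two cases the alcove $\fa\cap\mathcal A$ has exactly two special vertices, and $x_\omega$ is the other one. Inspection of the affine Dynkin diagrams (see \cite{FSS1}) gives
\begin{equation}\label{special}
\begin{gathered}
x_0\text{ and }x_\omega\text{ are special},\qquad 2(x_\omega-x_0)\in M,\\
kx_\omega\in P\text{ whenever }k\fa\text{ meets }P.
\end{gathered}
\end{equation}
For the last assertion, note that $k\fa$ meets $P$ exactly when $k$ is a multiple of the greatest common divisor of the sums of comarks over the $\omega$-orbits. This divisor is attained at the orbit defining $x_\omega$.

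The next lemma uses an argument familiar from the theory of almost commuting pairs \cite{BFM}.

\begin{lemma}\label{levi}
Let $u=t^as\in\tilde Z$, and let $L$ be the centralizer of $\fs$ in $G$. There is a rational special point $x=x(u)\in\fa$ such that $s$ is conjugate to $\e(x)$ in $L$. Moreover $M^*=P^s$.
\end{lemma}
\begin{proof}
We have $s\in L$, so the center of $L$ has real Lie algebra $\fs$. The derived group $L'$ is simply connected, with real Cartan algebra $\fs^\perp$. This space contains $x_0$ and $a=sx_0-x_0$.

The map $y\mapsto sy-a$ on $\fs^\perp$ belongs to the extended affine Weyl group of $L'$, and $x_0$ is its only fixed point. This point lies on no wall of $L'$, because the roots of $L'$ are constant on $\fa$ and $\fa$ meets the interior of $\mathcal A$. So the map preserves the alcove of $L'$ containing $x_0$. On that alcove it describes multiplication by $\e(-a)$ on conjugacy classes. Hence the class of $\e(x_0)$ is the only class of finite order in $L'$ that is stable under multiplication by $\e(a)$.

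Write $s=s'\e(\xi_0)$, with $s'\in L'$ and $\xi_0\in\fs$ rational. Then $\e(-x_0)s'\e(x_0)=\e(a)s'$. So $s'$ is conjugate to $\e(x_0)$ in $L'$, and we take $x=x_0+\xi_0$.

Now $s\e(\xi)$ is conjugate to $\e(x+\xi)$ for all $\xi\in\fs$. Let $\pi$ be the orthogonal projection to $\fs$. The class of $s\e(\xi)$ is invariant under $W_\omega$. It is also invariant under translation of $\xi$ by $\pi\check Q$, since $\e(\pi\check Q)\subset(1-s)T$. Each of these transformations of $x+\xi$ is therefore induced by an element of $\hat W$; by countability, one element works for all $\xi$. That element sends regular points of $\fa$ into $\fa$, so it commutes with $\omega$. Thus $x$ is special and $\pi\check Q\subset M$.

Conversely, an element of $\hat W^\omega$ acting on $\fa$ by a translation has linear part fixing $\fs$ pointwise, so the translation lies in $\pi\check Q$. Hence $M=\pi\check Q$ and $M^*=P^s$.
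\end{proof}

For $\lambda\in P_\ell^\omega$ put $v_\lambda=y_\lambda-\kappa x_\omega\in M^*$. Let $N_\omega$ be the number of reflections in $W_\omega$. Define
\begin{equation}\label{KP}
S^\omega_{\lambda\mu}=i^{-N_\omega}|M^*/\kappa M|^{-1/2}\sum_{w\in W_\omega}\det(w)\,\e\big((wv_\lambda,v_\mu)/\kappa\big).
\end{equation}
Up to complex conjugation, this is the Kac--Peterson matrix of the orbit Lie algebra. Its row $\lambda=\ell x_\omega$ is positive, by the Weyl denominator formula. Indeed, $\rho-\check hx_\omega$ is the only point of $M^*$ inside the alcove at level $\check h$, so it is the Weyl vector. In particular $S^\omega=1$ at level $0$.

\smallskip
\emph{The mixed case.} Suppose $\sigma\ne1$ and $Z\ne(1-\sigma)Z$. Then $\sigma$ has order $2$ and $\fg$ has type $A_{2m+1}$ or $D_r$. Define $\omega_+=J\sigma$ as follows.
\begin{itemize}
\item In type $A_{2m+1}$ it is the reflection $i\mapsto1-i$.
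\item In type $D_{2m+1}$ it is the reflection $i\mapsto2m+1-i$.
\item In type $D_{2m+2}$ it is an element of order $4$ in $Z\sigma$.
\end{itemize}
Put $\omega_-=J^{-1}\sigma$, so that $P_\ell^{\omega_-}=(P_\ell^{\omega_+})^*$.

The table gives the points $y\in\kappa\fa$ for $\omega_+$, in standard coordinates. Here $v=(v_1,\dots,v_m)$, $v^{\rm op}$ is its reverse, and $D_m^*=\bbZ^m\cup(\bbZ+\frac12)^m$. A vector $\xi\in\fs$ has entries $\pm\eta_j/2$ in the places of $\pm v_j$, so $(y,\xi)=\sum v_j\eta_j$.
\[
\begin{array}{c|c|c|c}
\fg&y&\text{lattice of }\eta&\text{eigenvalues}\\ \hline
A_{2m+1}&(\frac\kappa2,\ v,\ 0,\ -v^{\rm op})&\frac1\kappa\bbZ^m&-1,\ -1,\ -\e(\pm\eta_j)\\[3pt]
D_{2m+1}&(\frac\kappa4+v,\ \frac\kappa4,\ \frac\kappa4-v^{\rm op})&\frac2\kappa D_m^*&\pm1,\ \pm\e(\pm\eta_j/2)\\[3pt]
D_{2m+2}&(\frac\kappa2,\ \frac\kappa4+v,\ \frac\kappa4-v^{\rm op},\ 0)&\frac2\kappa\bbZ^m&\pm1,\ \pm i,\ \pm i\e(\pm\eta_j/2)
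\end{array}
\]
The last column refers to the vector representation. It lists the eigenvalues of $(s\e(\xi))^2$ in type $A$, and of $s\e(\xi)$ in type $D$.

\begin{lemma}\label{mixed}
If $\kappa$ is odd, then $P_\ell^{\omega_+}$ and $(\CT_\ell^\sigma)^J$ are empty. If $\kappa$ is even, the basis of plane waves consists of multiples of $\det(\sin2\pi v_i\eta_j)$, where $\eta$ lies in the indicated lattice and $\frac12>\eta_1>\dots>\eta_m>0$. Taking the class of $s\e(\xi)$ is a bijection from these $\eta$ to $(\CT_\ell^\sigma)^J$.
\end{lemma}
\begin{proof}
The walls of the alcove are $v_i=v_{i+1}$, $v_m=0$, and respectively $v_1=\frac\kappa2$, $v_1+v_2=\frac\kappa2$, $v_1=\frac\kappa4$. So $W_\omega$ is the group of signed permutations, and $(\kappa M)^*$ is the indicated lattice. The set $Y$ is nonempty exactly when $\kappa$ is even. Then $v$ runs over a coset of $\bbZ^m$. This coset is $\bbZ^m$ itself whenever the lattice allows a coordinate $\eta_j=\frac12$. The list of nonzero plane waves follows.

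Next we check the eigenvalues. In type $A$, $\Ad s$ has the form $X\mapsto-BX^TB^{-1}$, where $B$ is monomial with a nonzero diagonal entry. Since $\omega_+^2=1$, the matrix $B$ is symmetric. The matrix for $\sigma$ is alternating, so $s^2=-1$.

In type $D_{2m+1}$, $s$ exchanges the weight lines in pairs, and $s^2$ is scalar. It equals $1$, because $s$ is an orthogonal reflection on the middle plane.

In type $D_{2m+2}$, $s$ permutes cyclically the four lines belonging to the first and last coordinates, and exchanges the others in pairs. Since $\det s=-1$, its eigenvalues on those four lines are $\pm1,\pm i$. The root vector $e_{m+1}$ is the wedge of one of the pairs and is fixed by $s$, so $s^2=-1$ on that pair. Since $s^2$ fixes $e_2,\dots,e_m$, we have $s^2=-1$ on all the pairs. This proves the last column.

Finally we describe $\CT_\ell^\sigma$. In type $A$ it consists of the regular classes whose square has order dividing $\kappa$. The twining characters are characters of $Spin_{2m+3}$, and $J$ acts as the center of that group. So a class is fixed by $J$ exactly when its square has eigenvalue $-1$, and it is then determined by its square.

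In type $D_r$ the classes are determined by their eigenvalues $\pm1,\e(\pm\xi_i)$, where $\xi\in\kappa^{-1}D_{r-1}^*$ and $\frac12>\xi_1>\dots>\xi_{r-1}>0$. The element $J$ negates all eigenvalues. In each case the fixed classes are those in the table.
\end{proof}

For $c\in(\CT_\ell^\sigma)^J$, let $(S^{\omega_+}_{\lambda c})_\lambda$ be the unit vector obtained by rescaling $\det(\sin2\pi v_i\eta_j)$ by a positive number. Put $S^{\omega_-}_{\lambda^*c}=S^{\omega_+}_{\lambda c}$.

\section{Conformal blocks}

\subsection{Lifts}
For a pinned loop of class $\omega$, let $\tau$ be the lift that fixes the highest weight vectors. It is coherent. So are the natural action of $G[[t]]$ and the operators $\exp(x_\alpha\otimes f)$ for $f\in\bbC((t))$. The group $\Aut(\fg)(\bbC((t)))$ is generated by root elements and pinned loops, so coherent lifts always exist. Two of them differ by a character, by Schur's lemma. From now on all lifts are coherent.

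We may declare some of the marked points at which $\gamma$ is regular to be \emph{ordinary}. At an ordinary point $p$ we choose a \emph{value} $\tilde\gamma(p)\in G\sigma$ over $\gamma(p)$. It determines a local lift of $\gamma$ to $G[[t]]\sigma$, which we let act naturally. Write $\vec\nu$ for the weights at the ordinary points and $\vec\lambda$ for the other weights.

Two families of operators are \emph{equivalent} if they have the same eigenvalues, with multiplicities, after one is multiplied by a character of $(\ell,\vec\lambda)$. The character may not involve $\vec\nu$. We write $\doteq$ for the corresponding relation between traces. By propagation of vacua \cite[Proposition 2.3]{Be1}, adding marked points of weight $0$ gives an equivalent family. We add such points freely.

Every homomorphism $H_1(U,\bbZ)\to Z$ occurs as a monodromy. To see this, write $Z$ as a product of cyclic groups $\langle\e(a_k)\rangle$ of orders $N_k$. A $Z$-cover of $U$ is given by line bundles $L_k$ on $C$ with isomorphisms
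\begin{equation}\label{kummer}
L_k^{N_k}\simeq\mathcal O\Big(\sum_id_{ki}p_i\Big).
\end{equation}
The $N_k$-th power of a rational section of $L_k$ is a rational function $f_k$, and $\prod f_k^{a_k}\sigma$ has the required monodromy. Its additional singularities have trivial local monodromy, and we mark them with weight $0$. The sections can be chosen so that this map is regular at any given finite set of points with trivial local monodromy.

\begin{lemma}\label{inner}
\begin{enumerate}
\item Let $h:U\to G$ be a regular map that extends over the ordinary points. Then $\gamma$ and $\Ad(h)\gamma$, the latter with values $h(p)\tilde\gamma(p)$, give equivalent operators. Two maps with the same $\sigma$ and the same monodromy are related in this way.
\item For $N$ sufficiently divisible, $\Theta_\gamma^N$ is a scalar given by a character of $(\ell,\vec\lambda)$. If $\Theta_\gamma$ has finite order whenever its trace is nonzero, the lifts can be rescaled, without changing any trace, so that it always has finite order.
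\item After adding points of weight $0$, every $\gamma$ is conjugate to a reduced map.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Over the semilocal ring of the ordinary points, $G$ is generated by root elements. So $h$ is a product of elements $\exp(x_\alpha\otimes f)$ with $f$ regular at these points. Mark the poles of these functions. Each factor is then the exponential of a locally nilpotent operator from the block algebra, so it acts trivially on coinvariants. The product of the factors is a lift of $\Ad h$, and it is the natural lift at the ordinary points. For the last assertion, a map to $\Ad G$ with trivial monodromy lifts to $G$.

(2) For suitable $N$, the map $\gamma^N$ lifts to $h:U\to G$ with $h(p)=\tilde\gamma(p)^N$ at the ordinary points. By (1), $\Theta_\gamma^N$ is a character. Under the stated hypothesis, this character has finite order on the subgroup generated by the tuples with nonzero trace. Multiplying the lifts by a suitable character trivial on that subgroup makes it of finite order everywhere.

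(3) Conjugation by a map with monodromy $\mathbf m$ adds $(1-\sigma)\mathbf m$ to $\mon_\gamma$. Since $H_1(U,\bbZ)$ is free, we can replace $\mon_\gamma$ by any homomorphism with the same image in $\Hom(H_1(U,\bbZ),Z/(1-\sigma)Z)$. If this quotient of $Z$ has order $2$, an even number of the $J_i$ are nontrivial in it. Give half of them $d=1$ and half $d=-1$, and lift the remaining periods arbitrarily.
\end{proof}

\subsection{Degeneration}

\begin{proposition}\label{degen}
Let $C_0$ be any nodal pointed curve obtained topologically from $C$ by pinching disjoint loops in $U$ with trivial monodromy. The set of loops may be empty. There is a map $\gamma_0$ on $C_0$, regular at the nodes and with the same $\sigma$ and the induced monodromy, such that $\Theta_\gamma$ is equivalent to $\Theta_{\gamma_0}$. The values at ordinary points are transported by continuity.

If $C_0'$ is the normalization of $C_0$ at one node, then
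\begin{equation}\label{fact}
\tr\big(\Theta_{\gamma_0}\,|\,V_{\vec\lambda}(C_0)\big)=\sum_{\nu\in P_\ell^\sigma}\tr\big(\Theta_{\gamma_0}\,|\,V_{\vec\lambda,\nu,\nu^*}(C_0')\big).
\end{equation}
Here the two new points are ordinary and have equal values.
\end{proposition}
\begin{proof}
Join $C$ to $C_0$ by a path that realizes the pinching, and cover it by local families of pointed curves with smooth general fiber. By Lemma \ref{inner}(1), it is enough to treat one such family, with one choice of automorphism on it.

The data \eqref{kummer} also exist on a nodal fiber, since the cover is \'etale at the nodes. They extend to nearby fibers, because multiplication by $N_k$ is \'etale on the relative Picard scheme. Choose relative rational sections of the $L_k$ and mark their divisors. We obtain a family $\gamma_b=\prod f_{k,b}^{a_k}\sigma$, regular at the nodes and at the ordinary points. Near each marked section, $f_{k,b}$ is a fixed power of $t$ times a unit. Hence the lifts can be chosen to depend holomorphically on $b$. They give automorphisms $\Theta_b$ of the sheaves of conformal blocks, which are locally free \cite{TUY}.

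By Lemma \ref{inner}(2) and continuity, $\Theta_b^N$ is a scalar $\chi_b(\ell,\vec\lambda)$ on every fiber. Consider the subgroup generated by the tuples $(\ell,\vec\lambda)$ having nonzero blocks for some $\vec\nu$. It is finitely generated, and on it $\chi_b$ is a character depending continuously on $b$. Locally in $b$, choose a continuous $N$-th root of this character. The operators $\chi_b^{-1/N}\Theta_b$ have order dividing $N$, so their eigenvalues are locally constant. A character of a subgroup extends to the whole lattice, which proves the first claim.

The factorization isomorphism \cite{TUY} inserts the canonical invariant vector of $V_\nu\otimes V_\nu^*$. The diagonal action of an element of $G\sigma$ sends this vector to the corresponding vector for $\sigma\nu$. Only the summands with $\sigma\nu=\nu$ contribute to the trace, and \eqref{fact} follows.
\end{proof}

\section{A Kac--Walton formula for affine diagram automorphisms}

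Let $u=t^as$ be pinned of class $\omega$. Let $\lambda,\mu\in P_\ell^\omega$ and $\nu\in P_\ell^\sigma$. On $\bbP^1$ take $\gamma(z)=\Ad u(z)$, with the following data.
\begin{itemize}
\item At $0$, the module $\CH_\lambda$ with the lift $\tau$.
\item At $\infty$, the restricted dual $\CH_\mu'\simeq\CH_{\mu^*}$ with the contragredient of $\tau$.
\item At $1$, an ordinary point with weight $\nu$ and value $s$.
\end{itemize}
Let $N^u_\nu(\lambda,\mu)$ be the trace of the resulting operator. The following theorem extends \cite[Theorem 5.11]{Ho}.

\begin{theorem}\label{KW}
This operator has finite order, and
\begin{equation}\label{kw}
N^u_\nu(\lambda,\mu)=\sum_{w\in\hat W^\omega}\epsilon(w)\tr\big(s\,|\,V_\nu[y_\mu-wy_\lambda]\big),
\end{equation}
where brackets denote weight spaces. Each nonzero $\psi_\xi$ is an eigenvector of the matrix $N^u_\nu$, with eigenvalue $\chi_\nu(s\e(\xi))$.
\end{theorem}
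\begin{proof}
Put $\hat\fg^-=t^{-1}\fg[t^{-1}]$ and $\hat\fn^-=\fn^-\oplus\hat\fg^-$. Let them act on $E=\CH_\lambda\otimes V_\nu$, through evaluation at $t=1$ on the second factor.

The weights of $H_p(\fn^-,V_\eta)$ are dominant only for $p=0$. Hence the Hochschild--Serre spectral sequence gives
\[
H_p(\hat\fn^-,E)[\mu]\simeq\Hom_\fg\big(V_\mu,H_p(\hat\fg^-,E)\big).
\]
Teleman's theorem \cite{Te}, as stated in \cite[Theorem 5.9]{Ho}, says that the right side vanishes for $p>0$ when $\lambda,\mu,\nu\in P_\ell$. For $p=0$ it is the space of conformal blocks, by propagation of vacua. The identification tensors with the lowest weight vector of $\CH'_\mu$, which is fixed by our lift. So our operator is induced by $\tau\otimes s$. It has finite order, and its trace is the Lefschetz number of $\tau\otimes s$ on $H_*(\hat\fn^-,E)[\mu]$.

Filter the complex $\bigwedge\hat\fn^-\otimes\CH_\lambda\otimes V_\nu$ by the principal degree of its first two factors. This filtration is invariant, exhaustive and bounded below. The first page of its spectral sequence in weight $\mu$ is
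\[
\big(H_*(\hat\fn^-,\CH_\lambda)\otimes V_\nu\big)[\mu].
\]
By \cite{GL}, $H_*(\hat\fn^-,\CH_\lambda)$ has one line of weight $wy_\lambda-\rho$ for each $w\in\hat W$. So this page is finite-dimensional. The lines preserved by $\tau$ are those with $w\in\hat W^\omega$.

By the Koszul resolution, the twining Euler characteristic of $H_*(\hat\fn^-,\CH_\lambda)$ is the twining character of $\CH_\lambda$ divided by that of $U(\hat\fn^-)$. By \cite[Theorem 3.1]{FRS}, these are the characters of the corresponding irreducible and Verma modules of the orbit Lie algebra. The quotient is thus the Weyl--Kac numerator, and the line indexed by $w$ contributes the sign character of $\hat W^\omega$.

In type $A_{2m}$ with $u=\sigma\ne1$, our automorphism differs from the one permuting the Chevalley generators by the parity of the $\alpha_0$-degree. On the line indexed by $w$, this degree is $(|wy_\lambda|^2-|y_\lambda|^2)/2\kappa$. This gives the sign \eqref{extra}, and proves \eqref{kw}.

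The function $\beta\mapsto\tr(s|V_\nu[\beta])$ on $P^s$ is $W_\omega$-invariant. So for an $\epsilon$-equivariant function $\psi$ on $Y$, formula \eqref{kw} gives
\[
\sum_\mu N^u_\nu(\lambda,\mu)\psi(y_\mu)=\sum_{\beta\in P^s}\tr(s|V_\nu[\beta])\,\psi(y_\lambda+\beta).
\]
Taking $\psi=\psi_\xi$ proves the last assertion.
\end{proof}

For $u=\sigma$, and for $\omega=\omega_+$ by Lemma \ref{mixed}, we conclude that
\begin{equation}\label{three}
N^u_\nu(\lambda,\mu)=\sum_c\chi_\nu(c)\,S^\omega_{\lambda c}\overline{S^\omega_{\mu c}} .
\end{equation}

\section{Simple currents in genus zero}

In this section $\sigma=1$.

\subsection{Twisted morphisms}
Let $\mathcal C$ be the category of finite direct sums of the modules $\CH_\lambda$ of level $\ell\geq1$. We use the following results of Huang--Lepowsky \cite{HL} and Huang \cite{Hu}.

The category $\mathcal C$ is a ribbon fusion category. Its unit is $\one=\CH_0$, its twist is $\theta=\e(L_0)$, and $\dim\CH_\nu=S_{0\nu}/S_{00}$. The product $W\bx X$ carries a universal intertwining operator $\CY(w,z)v$. The associator identifies $\CY(w_1,z_1)\CY(w_2,z_2)v$ with $\CY(\CY(w_1,z_1-z_2)w_2,z_2)v$ for $z_1>z_2>z_1-z_2>0$. The braiding $b$ sends $\CY(w,z)v$ to $e^{zL_{-1}}\CY(v,e^{\pi i}z)w$.

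For $z_1>\dots>z_n=0$, the product
\[
[w]=\CY(w_1,z_1)\cdots\CY(w_{n-1},z_{n-1})w_n
\]
converges. Its components span $X=\CH_{\lambda_1}\bx\dots\bx\CH_{\lambda_n}$. Let $\one'$ be the vacuum functional. The map
\begin{equation}\label{blocks}
\Hom(X,\one)\to V_{\fg,\ell,\vec\lambda}(\bbP^1,\vec z)^*,\qquad f\mapsto\big(w\mapsto\langle\one',f[w]\rangle\big),
\end{equation}
is injective by the spanning property and the Ward identities. It is bijective, because both dimensions are computed from the same fusion rules.

Exponentiating the commutator formula for $\CY$ gives the identity of formal series
\begin{equation}\label{ward}
h(t)\,\CY(w,z)=\CY\big(h(z+t)w,z\big)\,h(t).
\end{equation}
We use it for $h\in G[[t]]$ and for $h=(1-z'/t)^a$.

For $u=t^as\in\tilde Z$, a \emph{$u$-morphism} is a linear map $\phi:X\to X'$ such that $\phi A=\Ad u(A)\phi$ for all $A\in\hat\fg$. We regard $u$ as part of the data. For $W\in\mathcal C$ there is a unique $u$-morphism $1_W\bx\phi$ with
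\begin{equation}\label{li}
(1_W\bx\phi)\,\CY(w,z)v=\CY\big(u(z+t)w,z\big)\phi v .
\end{equation}
Indeed, $u(z+t)=z^a(1+t/z)^as$ acts as Li's operator $\Delta(a,z)$ composed with $s$. By \cite[\S2]{Li}, the right side of \eqref{li} is an intertwining operator into $W\bx X'$ twisted by $\Ad u$.

This construction is natural in $W$ and respects composition, and $1_\one\bx\phi=\phi$. Also $1_W\bx(1_{W'}\bx\phi)=1_{W\bx W'}\bx\phi$. To check this, apply \eqref{ward} with $h(t)=u(z_2+t)$ to $\CY(w_1,z_1-z_2)w_2$. We therefore suppress associators. Partial traces over left tensor factors are defined for $u$-morphisms in the usual way.

If $\phi_i$ is a $u_i$-morphism of $X_i$, define a $u_1u_2$-morphism of $X_1\bx X_2$ by
\[
\phi_1*\phi_2=b^{-1}(1\bx\phi_1)\,b\,(1\bx\phi_2).
\]

\subsection{The operator on conformal blocks}
Let $u_1,\dots,u_n\in\tilde Z$ have product $1$ and classes $\omega_i$, and let $\lambda_i\in P_\ell^{\omega_i}$. The map
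\[
\gamma(z)=\Ad\big(u_1(z-z_1)\cdots u_n(z-z_n)\big)
\]
is regular at infinity and has class $\omega_i$ at $z_i$. Use the branches $0\le\arg(z-z_j)\le\pi$. Let $\Theta_j$ act on $\bigotimes_i\CH_{\lambda_i}$ by $\tau$ on the $j$-th factor, and by $u_j(z_i-z_j+t)$ on the $i$-th factor for $i\ne j$. Then
\[
\Theta_{\vec u}=\Theta_1\cdots\Theta_n
\]
is given by coherent lifts of $\gamma$. These are the natural lifts at the points where $u_i=1$.

On $X$, define the $u_j$-morphism $\Phi_j=\Phi_j(u_j)$ as follows: braid the $j$-th factor to the last position, apply $1\bx\tau$, and undo the braiding. Then $\Phi=\Phi_1\cdots\Phi_n=\tau*(\tau*\cdots)$ is an ordinary endomorphism of $X$.

\begin{proposition}\label{compare}
Under \eqref{blocks}, the transpose of $\Theta_{\vec u}$ is $f\mapsto f\Phi$.
\end{proposition}
\begin{proof}
Write $u_j=u=t^as$, and put $E_j=\exp\sum_{k>0}a(-k)z_j^k/k$. This is the action of $(1-z_j/t)^{-a}$. A $u$-morphism $\phi$ satisfies $\phi L_{-1}=(L_{-1}+a(-1))\phi$, and hence $\phi e^{z_jL_{-1}}=E_je^{z_jL_{-1}}\phi$. With \eqref{li} and the formula for the braiding, this gives
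\[
b^{-1}(1\bx\tau)b\ \CY(w_j,z_j)v=E_j\,\CY(\tau w_j,z_j)\,u(e^{\pi i}z_j+t)v .
\]
Take $v=\CY(w_{j+1},z_{j+1})\cdots w_n$. By \eqref{ward}, the last operator acts on each $w_i$ with $i>j$ as $u(z_i-z_j+t)$.

For $i<j$, formula \eqref{li} makes $u(z_i+t)$ act on $w_i$. Moving $E_j$ to the left by \eqref{ward} multiplies this by $(1-z_j/(z_i+t))^a$. The result is again $u(z_i-z_j+t)$. So $\Phi_j[w]=E_j[\Theta_jw]$, as formal series expanded in the region $z_1>\dots>z_n$.

Twisted morphisms normalize the space spanned by the $h(-k)$, $h\in\fh$, for each $k>0$. Therefore $\Phi[w]=E[\Theta_{\vec u}w]$, where $E$ is the exponential of a series in such operators. Since $\one'fE=\one'f$, we get $\langle\one',f\Phi[w]\rangle=\langle\one',f[\Theta_{\vec u}w]\rangle$. Both series converge, so the identity holds at the given points.
\end{proof}

Let $J_u$ be the vacuum module twisted by $\Ad u$. By \eqref{li}, the twist of any $X'$ by $\Ad u$ is $X'\bx J_u$. In particular there are associative identifications $J_u\bx J_{u'}=J_{uu'}=J_{u'}\bx J_u$. Under them the braiding of $J_u$ with $J_{u'}$ is a scalar $\beta(u,u')$. By the hexagon axioms, $\beta$ is a bicharacter of the finite group $\tilde Z$.

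\begin{lemma}\label{law}
On conformal blocks, $\Theta_{\vec u}\Theta_{\vec u'}=\prod_{i<j}\beta(u'_i,u_j)\,\Theta_{\vec u\vec u'}$. In particular $\Theta_{\vec u}$ has finite order.
\end{lemma}
\begin{proof}
View $\tau$ as a morphism $\CH_{\lambda_i}\to\CH_{\lambda_i}\bx J_u$. By naturality of the braiding, $\Phi_i(u)$ is this morphism followed by braiding $J_u$ past the factors to its right. For $i<j$, the composites $\Phi_j(u')\Phi_i(u)$ and $\Phi_i(u)\Phi_j(u')$ thus differ by one braiding of $J_u$ with $J_{u'}$, that is, by $\beta(u,u')$. Also $\Phi_i(u)\Phi_i(u')=\Phi_i(uu')$. Reorder the factors and apply Proposition \ref{compare}.
\end{proof}

\subsection{Hopf links}
Let $\phi$ be a $u$-morphism of $X$, and let $W\in\mathcal C$. Define $H_W(\phi)$ to be the partial trace over $X$ of
\[
b_{W,X}\,(1_W\bx\phi)\,b_{X,W}:X\bx W\to X\bx W .
\]
This is a $u$-morphism of $W$. We write $H_\mu$ when $W=\CH_\mu$.

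\begin{lemma}\label{mult}
$H_W(\phi_1*\phi_2)=H_W(\phi_1)H_W(\phi_2)$.
\end{lemma}
\begin{proof}
On three factors, let $b_1$ and $b_2$ braid the first two and the last two. Let $K_i$ apply $\phi_i$ to the last factor; it commutes with $b_1$. We must take the partial trace over $X_1\bx X_2$ of
\[
b_2b_1\,(b_2^{-1}K_1b_2K_2)\,b_1b_2=b_1^{-1}(b_2K_1b_2)\,b_1\,(b_2K_2b_2).
\]
The equality follows from the braid relation. The factor $b_2K_2b_2$ does not involve $X_1$. By naturality of the braiding, the partial trace of $b_1^{-1}(b_2K_1b_2)b_1$ over $X_1$ is $1_{X_2}\bx H_W(\phi_1)$. Now take the partial trace over $X_2$.
\end{proof}

Put $\theta_\lambda=\e((|y_\lambda|^2-|\rho|^2)/2\kappa)$. For $\lambda,\mu\in P_\ell^\omega$ define
\begin{equation}\label{hopfS}
\mathsf S^u_{\lambda\mu}=\theta_\lambda\theta_\mu\sum_{\nu\in P_\ell}S_{0\nu}\theta_\nu^{-1}N^u_\nu(\lambda,\mu).
\end{equation}

\begin{lemma}\label{hopf}
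Let $\tau_\lambda$ be the operator $\tau$ on $\CH_\lambda$, regarded as a $u$-morphism. Then $H_\mu(\tau_\lambda)=(\mathsf S^u_{\lambda\mu}/S_{0\mu})\,\tau_\mu$ if $\mu\in P_\ell^\omega$, and $H_\mu(\tau_\lambda)=0$ otherwise.
\end{lemma}
\begin{proof}
If $\omega\mu\ne\mu$, then $\CH_\mu$ has no nonzero $u$-morphism to itself. Suppose $\omega\mu=\mu$. By \eqref{li} at $z=1$,
\begin{equation}\label{module}
N^u_\nu(\lambda,\mu)=\tr\big(f\mapsto\tau_\mu^{-1}f(1\bx\tau_\lambda)\ \big|\ \Hom(\CH_\nu\bx\CH_\lambda,\CH_\mu)\big).
\end{equation}
Put $X=\CH_\lambda$ and $W=\CH_\mu$. Let $\mathrm{ev}:X^*\bx X\to\one$ and $\mathrm{coev}:\one\to X^*\bx X$ be the maps that define the partial trace. Sliding both braidings across these maps gives
\[
H_W(\tau_\lambda)=(1_W\bx\mathrm{ev})\,(b^{-2}\bx\tau_\lambda)\,(1_W\bx\mathrm{coev}),
\]
where $b^{-2}$ acts on $W\bx X^*$. By the balancing axiom, $b^{-2}$ acts on a summand $\CH_\nu$ as $\theta_\lambda\theta_\mu\theta_\nu^{-1}$.

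Choose inclusions $\iota_k$ and dual projections $\pi_k$ for the summands $\CH_\nu$ of $W\bx X^*$. The maps $f_k=(1\bx\mathrm{ev})(\iota_k\bx1)$ form a basis of $\Hom(\CH_\nu\bx X,W)$. The maps $f^k=(\pi_k\bx1)(1\bx\mathrm{coev})$ satisfy
\[
f_kf^l=\delta_{kl}\,\frac{\dim\CH_\nu}{\dim\CH_\mu}=\delta_{kl}\,\frac{S_{0\nu}}{S_{0\mu}}.
\]
Hence $\sum_kf_k(1\bx\tau_\lambda)f^k=(S_{0\nu}/S_{0\mu})N^u_\nu(\lambda,\mu)\tau_\mu$, by \eqref{module}. Summing over $\nu$ proves the lemma.
\end{proof}

\begin{proposition}\label{gauss}
With $x=x(u)$ as in Lemma \ref{levi},
\begin{equation}\label{phase}
\mathsf S^u_{\lambda\mu}=\e\Big(\ell\big(\tfrac12|x_0|^2+|x_\omega|^2\big)+(\mu-\lambda,\,x-x_\omega)\Big)\,S^\omega_{\lambda\mu}.
\end{equation}
\end{proposition}
\begin{proof}
We first show that $\kappa x\in P$ whenever $Y\neq\emptyset$. By \eqref{module} and associativity, the matrices $N^u_\nu$ form a representation of the fusion ring. By Theorem \ref{KW}, each nonzero $\psi_\xi$ therefore gives a character $\nu\mapsto\chi_\nu(\e(x+\xi))$ of that ring. Suppose $\ell$ is so large that $P_\ell$ contains all fundamental weights. Then $\e(x+\xi)$ is conjugate to some $t_\mu$, so $\kappa(x+\xi)\in P$. Since $\kappa\xi\in M^*=P^s$, we get $\kappa x\in P$. The integers $k$ for which $k\fa$ meets $P$ form a group, and so do those with $kx\in P$. Hence the claim holds at all levels.

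Put $D=|M^*/\kappa M|$, $y=y_\lambda$ and $y'=y_\mu$. Fourier inversion in \eqref{kw} gives
\[
N^u_\nu(\lambda,\mu)=\frac1D\sum_{\eta\in\kappa^{-1}Y/M}\chi_\nu(\e(\eta))\sum_{w\in\hat W^\omega/M}\epsilon(w)\,\e\big((wy-y',\eta-x)\big).
\]
The inner sum vanishes when $\eta$ lies on a wall. To see this, represent the cosets by the stabilizer of the special point $x$, and use $y-\kappa x\in M^*$.

For the remaining $\eta$, the element $\e(\eta)$ is conjugate to some $t_{\mu'}$. The modular relation for the Kac--Peterson matrices \cite[Chapter 13]{Ka} gives
\[
\sum_\nu S_{0\nu}\theta_\nu^{-1}\chi_\nu(t_{\mu'})=\e\Big(-\frac{\ell\dim\fg}{8\kappa}\Big)\theta_{\mu'} .
\]
The function $\e(|y|^2/2\kappa)$ on $P$ is invariant under $\hat W$ at level $\kappa$. Also $|\rho|^2=\check h\dim\fg/12$. Substituting in \eqref{hopfS} and writing $\beta=y'-wy\in M^*$, we obtain
\[
\mathsf S^u_{\lambda\mu}=\frac{\e(-\dim\fg/8)}{D}\sum_w\epsilon(w)\,\e\Big(\frac{|wy|^2+|y'|^2}{2\kappa}+(\beta,x)\Big)\sum_\eta\e\Big(\frac{\kappa|\eta|^2}2-(\beta,\eta)\Big).
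\]
Complete the square in the last sum, and write $|\eta|^2=|x_0|^2+|\eta-x_0|^2$. We use the Gauss sum formula of van der Blij \cite{vdB}. It says that if $\kappa(M,M)\subset\bbZ$ and $\e(\kappa|\zeta|^2/2)$ is $M$-periodic on a coset of $\kappa^{-1}M^*$ in $\fs$, then its sum over that coset modulo $M$ is $D^{1/2}\e(\dim\fs/8)$. Thus
\[
\mathsf S^u_{\lambda\mu}=\e\Big(\frac{\dim\fs-\dim\fg}8+\frac{\kappa|x_0|^2}2\Big)D^{-1/2}\sum_w\epsilon(w)\,\e\Big(\frac{(wy,y')}\kappa+(y'-wy,x)\Big).
\]

Now let $w$ run over the stabilizer of $x_\omega$, identified with $W_\omega$. The last exponent equals
\[
\frac{(wv_\lambda,v_\mu)}\kappa+(v_\mu-wv_\lambda,\,x-x_\omega)+2(v_\mu,x_\omega-x_0)+\kappa|x_\omega|^2 .
\]
The third term is an integer by \eqref{special}. In the second term we may replace $wv_\lambda$ by $v_\lambda$ modulo $\bbZ$, because $x$ and $x_\omega$ are both special. This proves \eqref{phase} up to a constant independent of $\ell$, $\lambda$ and $\mu$.

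The computation is also valid for $\ell=0$, with $N^u_0(0,0)=1$ given by \eqref{kw}. There $\mathsf S^u=S^\omega=1$, so the constant is $1$.
\end{proof}

\begin{theorem}\label{genus0}
With $\mathsf S^u$ given by \eqref{phase},
\[
\tr\big(\Theta_{\vec u}\,|\,V_{\fg,\ell,\vec\lambda}(\bbP^1,\vec z)\big)=\sum_\mu S_{0\mu}^{2-n}\prod_{i=1}^n\mathsf S^{u_i}_{\lambda_i\mu},
\]
where $\mu$ runs over the weights in $P_\ell$ fixed by all $\omega_i$. This sum differs from $\sum_\mu S_{0\mu}^{2-n}\prod_iS^{\omega_i}_{\lambda_i\mu}$ by a character of finite order. The character does not involve the weights at the points with $u_i=1$.
\end{theorem}
\begin{proof}
For $u=1$, Lemma \ref{hopf} and Proposition \ref{gauss} give $H_\mu(1_{\CH_\nu})=S_{\nu\mu}/S_{0\mu}$. Decompose $X$ into simple objects. Since $\sum_\mu S_{0\mu}S_{\nu\mu}=\delta_{\nu0}$, we get
\[
\tr\big(\Phi\,|\,\Hom(X,\one)\big)=\sum_\mu S_{0\mu}^2\,H_\mu(\Phi).
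\]
By Lemma \ref{mult}, $H_\mu(\Phi)=\prod_iH_\mu(\tau_{\lambda_i})$. Apply Lemma \ref{hopf}. The product of the operators $\tau$ on $\CH_\mu$ is the identity, since it is a morphism fixing the highest weight vector. With Proposition \ref{compare}, this proves the formula.

For the second claim, we must show that $\prod_i\e((\mu,x(u_i)-x_{\omega_i}))$ is independent of the fixed weight $\mu$ of level $\ell$. It is then a character of $\ell$. Let $\beta$ be the difference of two fixed weights. It defines a character of its centralizer in $G$. That centralizer contains each $s_i=u_i(1)$, as well as the group $L$ of Lemma \ref{levi} for each $u_i$. Hence
\[
\prod_i\e((\beta,x(u_i)))=\prod_i\beta(s_i)=\beta(s_1\cdots s_n)=1 .
\]
Also $(\beta,x_{\omega_i})=0$, except in types $B_r$ and $C_{2r}$. In those types $2(\beta,x_{\omega_i})\in\bbZ$, and the unique nontrivial element of $Z$ occurs an even number of times. So $\prod_i\e((\beta,x_{\omega_i}))=1$ as well.
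\end{proof}

\section{The trace formula}\label{proof}

\subsection{Gluing}
We prove a slightly stronger statement than Theorem \ref{main}.
\begin{enumerate}
\item[(F)] Let the values at the ordinary points be obtained by continuing one branch of a lift of $\gamma$ along paths in $U$. Then $\Theta_\gamma$ is equivalent to a family of operators whose traces are given by \eqref{formula}, and which have finite order whenever the trace is nonzero.
\end{enumerate}
The choice of branch is immaterial, by Lemma \ref{inner}(1). So is the choice of paths: it changes a value by some $z\in Z_\gamma$, and $\nu(z)\chi_\nu(c)=\chi_\nu(zc)=\chi_\nu(c)$ for the classes $c$ in \eqref{formula}. By Lemma \ref{inner}(2), statement (F) implies the first assertion of Theorem \ref{main}.

\begin{lemma}\label{glue}
Cut $C$ along a simple loop in $U$ with trivial monodromy, and replace the two new boundary circles by ordinary points. If \emph{(F)} holds on each resulting component, then it holds on $C$.
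\end{lemma}
\begin{proof}
Apply Proposition \ref{degen}. If the loop separates, choose the branches on the two components so that they agree at the node. Then insert \eqref{formula} in \eqref{fact} and use $\sum_\nu S^\sigma_{\nu c}\overline{S^\sigma_{\nu c'}}=\delta_{cc'}$.

If the loop does not separate, the equal values in \eqref{fact} differ from values on a single branch by the monodromy $K$ of a loop through the node. The sum over $\nu$ then contributes
\[
\sum_\nu\nu(K)\,|S^\sigma_{\nu c}|^2=\delta_{Kc,c}.
\]
Here $K$ and the monodromy group of the cut curve generate $Z_\gamma$. In both cases we obtain \eqref{formula} for $C$.

If the trace is nonzero, then some summand in \eqref{fact} has nonzero trace, so the operator has finite order on that summand. A power of the operator is scalar, so it has finite order on the whole space.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
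By Lemma \ref{inner}(1), we may take the marked points with $J_i=1$ to be ordinary. We disregard the auxiliary singularities of weight $0$ when counting points, and we add ordinary points of weight $0$ when stability requires it.

\smallskip
\emph{Case 1: $\sigma\neq1$.} Write $\mon_\gamma=J^d$, with $d=0$ if $J=1$. Group the points with $d=\pm1$ into pairs of opposite sign, and enclose the pairs in disjoint discs. Each handle contains a nonseparating loop on which $d$ vanishes. Complete these loops and the boundaries of the discs to a pants decomposition. Then $d$ vanishes on all its loops.

Each resulting sphere has either three ordinary points, or one ordinary point and two points of classes $\omega_+$ and $\omega_-$. On such a sphere, (F) follows from Lemma \ref{inner}(1) and \eqref{three}. Lemma \ref{glue} gives (F) on $C$.

If $\gamma=\sigma$ is constant, use the constant family in Proposition \ref{degen}, with all points ordinary. Then $\Theta_b^N=1$, so no character occurs at any step. This proves the last assertion of the theorem, and the same argument applies to $\gamma=1$.

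\smallskip
\emph{Case 2: $\sigma=1$ and $Z_\gamma/\langle J_1,\dots,J_n\rangle$ is cyclic.} Suppose first that $g=0$. By Proposition \ref{degen}, we can move the marked points to the real line. Choose $u_i\in\tilde Z$ of classes $J_i$ with product $1$, taking $u_i=1$ at the ordinary points. Then (F) follows from Lemma \ref{inner}(1), Lemma \ref{law} and Theorem \ref{genus0}.

By Lemma \ref{glue}, (F) now holds whenever there are $g$ disjoint loops with trivial monodromy and connected complement. Such loops exist in the present case. Indeed, each handle contains a nonseparating loop with monodromy in $\langle J_1,\dots,J_n\rangle$. Sliding it across marked points makes its monodromy trivial.

\smallskip
\emph{Case 3: the remaining case.} Now $\fg$ has type $D_{2m}$, all $J_i=1$, and $Z_\gamma=Z\simeq(\bbZ/2)^2$. First take a single ordinary point $q$, with weight $\nu$, and normalize the operator to have finite order. Since $S$ is invertible, its trace can be written uniquely as $\sum_\mu f_\mu\chi_\nu(t_\mu)$.

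Attach at $q$ a sphere whose other points have classes $J'_i$ and weights $\lambda'_i$. By \eqref{fact} and the case of genus zero, the trace on a smoothing is
\begin{equation}\label{attach}
\doteq\ \sum_\mu f_\mu\prod_i\frac{S^{J'_i}_{\lambda'_i\mu}}{S_{0\mu}},
\end{equation}
summed over the $\mu$ fixed by all $J_i'$. Taking all $J_i'=1$, we see that it suffices to prove $f_\mu\doteq S_{0\mu}^{2-2g}$ for $\mu\in P_\ell^Z$, and $f_\mu=0$ otherwise.

Attach two copies of $(C,q)$ to a sphere with one further ordinary point. The trace is $\doteq\sum_\mu f_\mu^2S_{0\mu}^{-2}\chi_\nu(t_\mu)$. On the smoothing $C\#C$, the monodromy vanishes on the diagonal Lagrangian in homology modulo $2$. The mapping class group acts transitively on such Lagrangians. So there are $2g$ disjoint loops with trivial monodromy and connected complement, and (F) holds by Case 2. Comparing the coefficients of $\chi_\nu(t_\mu)$ shows that $f_\mu=0$ unless $\mu\in P_\ell^Z$.

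If $P_\ell^Z\ne\emptyset$, then $\ell$ is even. Choose $K\ne1$ in $Z$. In \eqref{attach}, take one ordinary point and two points of class $K$ and weight $\ell x_K$. Case 2 applies to the smoothing, since $Z/\langle K\rangle$ is cyclic. The entries $S^K_{\ell x_K,\mu}$ are nonzero. Comparing the coefficients of $\chi_\nu(t_\mu)$ again gives $f_\mu=\chi(\ell)S_{0\mu}^{2-2g}$ on $P_\ell^Z$, for a character $\chi$. Its values are roots of unity, because it compares two normalizations of finite order. This proves (F) and completes the proof of Theorem \ref{main}. \qed

\begin{remark}\label{nodal}
Formula \eqref{fact} and the computation in Lemma \ref{glue} apply directly to a nodal curve on which $\gamma$ is regular at the nodes. So \eqref{formula} holds there too, with $g$ the arithmetic genus. In particular, it includes the case of stable curves considered in \cite{Ho}.
\end{remark}

\subsection{Proof of Theorem \ref{twining}}
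Let $\omega$ generate $Z_\gamma$. Put $\check\kappa=k+m$, so that $\kappa=N\check\kappa$. For $\mu\in P_\ell^\omega$, let $\check y=\check\mu+\check\rho$ be the shifted weight of $sl_m$. The coordinates of $y_\mu$ are
\[
\check y_j+\check\kappa\Big(\frac{N-1}2-a\Big),\qquad 1\le j\le m,\quad 0\le a<N .
\]
Hence $v_\mu=(\check y,\dots,\check y)$, and \eqref{KP} is the matrix $\check S$ of $sl_m$ at level $k$.

We have $S_{0\mu}=(mN)^{-1/2}\kappa^{-(mN-1)/2}\prod_{\alpha>0}2\sin\big(\pi(\alpha,y_\mu)/\kappa\big)$. Group the factors using
\[
\prod_{a=0}^{N-1}\big|2\sin\pi(x+a/N)\big|=|2\sin\pi Nx|,\qquad\prod_{0\le a<b<N}2\sin\frac{\pi(b-a)}N=N^{N/2}.
\]
This gives
\[
S_{0\mu}=\Big(\frac m{k+m}\Big)^{(N-1)/2}\check S_{0\check\mu}^{\,N}.
\]
Let $n'$ be the number of branch points. The Riemann--Hurwitz formula gives
\[
N(2-2g-n')=2-2\tilde g-n',\qquad (N-1)(2g-2+n')=2(\tilde g-g).
\]
So \eqref{formula} becomes
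\[
\Big(\frac{k+m}m\Big)^{\tilde g-g}\sum_{\check\mu}\check S_{0\check\mu}^{\,2-2\tilde g-n'}\prod_i\check S_{\check\lambda_i\check\mu}.
\]
The sum is the Verlinde formula for $sl_m$ on $(\tilde C,\vec q)$. \qed

\begin{thebibliography}{FSS2}
\bibitem[AM]{AM} J.~E. Andersen and G. Masbaum, \emph{Involutions on moduli spaces and refinements of the Verlinde formula}, Math. Ann. 314 (1999).
\bibitem[BK]{BK} B. Bakalov and A. Kirillov, Jr., \emph{Lectures on tensor categories and modular functors}, AMS, 2001.
\bibitem[Ba]{Ba} P. Bantay, \emph{The untwisted stabilizer in simple current extensions}, Phys. Lett. B 396 (1997).
\bibitem[Be1]{Be1} A. Beauville, \emph{Conformal blocks, fusion rules and the Verlinde formula}, arXiv:alg-geom/9405001.
\bibitem[Be2]{Be2} A. Beauville, \emph{The Verlinde formula for $PGL(p)$}, arXiv:alg-geom/9609017.
\bibitem[vdB]{vdB} F. van der Blij, \emph{An invariant of quadratic forms mod 8}, Indag. Math. 21 (1959).
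\bibitem[BFM]{BFM} A. Borel, R. Friedman and J. Morgan, \emph{Almost commuting elements in compact Lie groups}, Mem. Amer. Math. Soc. 157 (2002).
\bibitem[DM]{DM} T. Deshpande and S. Mukhopadhyay, \emph{Crossed modular categories and the Verlinde formula for twisted conformal blocks}, arXiv:1909.10799.
\bibitem[Fa]{Fa} G. Faltings, \emph{A proof for the Verlinde formula}, J. Algebraic Geom. 3 (1994).
\bibitem[FRS]{FRS} J. Fuchs, U. Ray and C. Schweigert, \emph{Some automorphisms of generalized Kac--Moody algebras}, J. Algebra 191 (1997); arXiv:q-alg/9605046.
\bibitem[FSS1]{FSS1} J. Fuchs, B. Schellekens and C. Schweigert, \emph{From Dynkin diagram symmetries to fixed point structures}, Comm. Math. Phys. 180 (1996).
\bibitem[FSS2]{FSS2} J. Fuchs, B. Schellekens and C. Schweigert, \emph{A matrix $S$ for all simple current extensions}, arXiv:hep-th/9601078.
\bibitem[FS1]{FS1} J. Fuchs and C. Schweigert, \emph{The action of outer automorphisms on bundles of chiral blocks}, Comm. Math. Phys. 206 (1999); arXiv:hep-th/9805026.
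\bibitem[FS2]{FS2} J. Fuchs and C. Schweigert, \emph{Bundles of chiral blocks and boundary conditions in CFT}, arXiv:hep-th/0001005.
\bibitem[GL]{GL} H. Garland and J. Lepowsky, \emph{Lie algebra homology and the Macdonald--Kac formulas}, Invent. Math. 34 (1976).
\bibitem[Ho]{Ho} J. Hong, \emph{Conformal blocks, Verlinde formula and diagram automorphisms}, arXiv:1610.02975.
\bibitem[HK]{HK} J. Hong and S. Kumar, \emph{Conformal blocks for Galois covers of algebraic curves}, arXiv:1807.00118.
\bibitem[Hu]{Hu} Y.-Z. Huang, \emph{Rigidity and modularity of vertex tensor categories}, Commun. Contemp. Math. 10 (2008).
\bibitem[HL]{HL} Y.-Z. Huang and J. Lepowsky, \emph{Intertwining operator algebras and vertex tensor categories for affine Lie algebras}, Duke Math. J. 99 (1999).
\bibitem[Ja]{Ja} J.~C. Jantzen, \emph{Darstellungen halbeinfacher algebraischer Gruppen und zugeordnete kontravariante Formen}, Bonner Math. Schriften 67 (1973).
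\bibitem[Ka]{Ka} V. Kac, \emph{Infinite-dimensional Lie algebras}, 3rd ed., Cambridge University Press, 1990.
\bibitem[Ko]{Ko} B. Kostant, \emph{The principal three-dimensional subgroup and the Betti numbers of a complex simple Lie group}, Amer. J. Math. 81 (1959).
\bibitem[KM]{KM} D. Krepski and E. Meinrenken, \emph{On the Verlinde formulas for $SO(3)$-bundles}, arXiv:1106.4854.
\bibitem[Li]{Li} H. Li, \emph{The physics superselection principle in vertex operator algebra theory}, J. Algebra 196 (1997).
\bibitem[Me]{Me} E. Meinrenken, \emph{Verlinde formulas for nonsimply connected groups}, arXiv:1706.04045.
\bibitem[Op]{Op} D. Oprea, \emph{The Verlinde bundles and the semihomogeneous Wirtinger duality}, arXiv:0812.4962.
\bibitem[Te]{Te} C. Teleman, \emph{Lie algebra cohomology and the fusion rules}, Comm. Math. Phys. 173 (1995).
\bibitem[TUY]{TUY} A. Tsuchiya, K. Ueno and Y. Yamada, \emph{Conformal field theory on universal family of stable curves with gauge symmetries}, Adv. Stud. Pure Math. 19 (1989).
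\end{thebibliography}
\end{document}
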